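\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}\newcommand{\cR}{\mathcal R}
\newcommand{\fX}{\mathfrak X_\uparrow}\newcommand{\Rd}{\mathbb R^4_\uparrow}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
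\newcommand{\bw}{\mathbf w}\newcommand{\bv}{\mathbf v}\newcommand{\bu}{\mathbf u}
\newcommand{\bi}{\mathbf i}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\odd}{odd}\DeclareMathOperator{\even}{even}

\title{Universality of the extended directed landscape:\\ from one path to many}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The extended directed landscape records the largest total length of $k$ disjoint paths in the directed landscape. Dauvergne and Zhang showed, by way of the RSK correspondence, that it is the scaling limit of multi-point Brownian last passage percolation. We show that no solvable structure is needed in the prelimit. For lattice last passage percolation or a directed polymer with i.i.d.\ weights of any law, convergence to the directed landscape implies convergence to the extended directed landscape. It therefore also implies convergence of disjoint optimizers and convergence to the Airy line ensemble. For distinct endpoints, the weights need only be independent. The results apply unconditionally to exponential and geometric last passage percolation and to the log-gamma polymer.

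The proofs rest on an axiomatic characterization of the extended landscape and on a van den Berg--Kesten inequality that holds at every temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Last passage percolation and directed polymers}

Place an independent random weight $\omega(i,j)\in\R$ at every site of $\Z^2$, and regard $j$ as time. A \textbf{lattice path} from $(i,j)$ to $(i',j')$ is a function $\pi:\{j,\dots,j'\}\to\Z$ with increments in $\{0,1\}$, $\pi(j)=i$ and $\pi(j')=i'$. These are the usual up-right paths in sheared coordinates. The weight of $\pi$ is $\omega(\pi)=\sum_{l=j+1}^{j'}\omega(\pi(l),l)$. For strictly increasing $\bi,\bi'\in\Z^k$ and $\beta\in(0,\infty)$, define the \textbf{free energy}
\begin{equation}\label{E:F}
F(\bi,j;\bi',j')=\frac1\beta\log\sum_{\pi_1<\dots<\pi_k}\exp\Big(\beta\sum_{a=1}^k\omega(\pi_a)\Big),
\end{equation}
where $\pi_a$ goes from $(i_a,j)$ to $(i'_a,j')$. For $\beta=\infty$ we let $F$ be the maximum of $\sum_a\omega(\pi_a)$. Thus $\beta=\infty$ is last passage percolation (LPP), and $\beta<\infty$ is a directed polymer.

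To pass to a limit we need a slope $\rho$, centering constants $\alpha,\alpha'$, and scales $\ell_n,\sigma_n$. We identify the site $(i,j)$ with the \textbf{rescaled site} $((i-\rho j)/\ell_n,\,j/n)$, and on tuples of rescaled sites we set
\begin{equation}\label{E:Ln}
\cL_n=\sigma_n^{-1}\bar F,\qquad \bar F(\bi,j;\bi',j')=F(\bi,j;\bi',j')-k\alpha(j'-j)-\alpha'\sum_{a=1}^k(i'_a-i_a).
\end{equation}
We extend $\cL_n$ to arguments $(\bx,s)$ with $\bx\in\R^k_\le=\{x_1\le\dots\le x_k\}$ by the rounding $j=\lfloor sn\rfloor$, $i_1=\lfloor\rho j+\ell_nx_1\rfloor$, $i_a=\lfloor\rho j+\ell_nx_a\rfloor\vee(i_{a-1}+1)$.

\subsection{The extended directed landscape}

For $k=1$, the KPZ universality conjecture predicts that $\cL_n$ converges to the \textbf{directed landscape} $\cL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. This is a random continuous function on $\Rd=\{(x,s;y,t):s<t\}$. It assigns to a continuous path $\pi:[s,t]\to\R$ the length
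\[
\|\pi\|_\cL=\inf_{s=t_0<\dots<t_m=t}\ \sum_{l=1}^m\cL(\pi(t_{l-1}),t_{l-1};\pi(t_l),t_l).
\]
Let $\fX$ be the set of all $(\bx,s;\by,t)$ with $s<t$ and $\bx,\by\in\R^k_\le$ for some $k$. Dauvergne and Zhang \cite{DZ} defined the \textbf{extended directed landscape} on $\fX$ by
\begin{equation}\label{E:ext}
\cL(\bx,s;\by,t)=\sup\sum_{a=1}^k\|\pi_a\|_\cL,
\end{equation}
where $\pi_a$ goes from $(x_a,s)$ to $(y_a,t)$ and $\pi_1<\dots<\pi_k$ on $(s,t)$. A maximizing tuple is a \textbf{disjoint optimizer}. Their main result \cite[Theorems 1.5--1.8]{DZ} is that multi-point Brownian LPP converges to \eqref{E:ext}, together with its optimizers. The proof uses the RSK isometry and the exact law of the RSK image of independent Brownian motions.

\subsection{From one path to many}

Since \eqref{E:ext} is a function of the directed landscape, one may ask whether convergence for $k=1$ already forces convergence for every $k$. The difficulty is that disjoint lattice paths can become indistinguishable in the limit. Two paths might run side by side along a favourable route and each collect its full weight, so that the limit exceeds \eqref{E:ext}. Even if this happened only on a null set of times it could matter, because a time interval of length $r$ carries weight of order $r^{1/3}$. Our main theorem rules this out.

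All convergence of random functions below is in law, uniformly on compact sets.

\begin{theorem}\label{T:main}
Let the weights be i.i.d.\ with any law on $\R$. Fix $\beta\in(0,\infty]$, $\rho\in(0,1)$, $\alpha,\alpha'\in\R$ and $\tau,\chi>0$, and set $\ell_n=\tau n^{2/3}$, $\sigma_n=\chi n^{1/3}$. The following are equivalent.
\begin{enumerate}[label=(\alph*),nosep]
\item $\cL_n(0,0;\cdot,\cdot)$ converges on $\R\times(0,\infty)$ to the narrow wedge KPZ fixed point $\cL(0,0;\cdot,\cdot)$.
\item $\cL_n$ converges on $\Rd$ to the directed landscape.
\item $\cL_n$ converges on $\fX$ to the extended directed landscape.
\end{enumerate}
\end{theorem}

No moment or tail bound is assumed. The new implication is (b)$\Rightarrow$(c); the implication (a)$\Rightarrow$(b) follows quickly from \cite{DZ24}. We do not prove (a) for general weights, which is the single-path universality conjecture. The theorem says that the multi-path conjecture is equivalent to it, for each weight law separately.

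Away from coinciding endpoints, independence is all that we use. Let $\fX^\circ\subset\fX$ be the set on which $\bx$ and $\by$ are strictly increasing.

\begin{theorem}\label{T:array}
For each $n$, let the weights be independent, with laws that may depend on $n$ and on the site. Let $\beta\in(0,\infty]$, $\rho\in[0,1]$, $\alpha$ and $\alpha'$ also depend on $n$, and assume that $\ell_n\to\infty$ and $\beta\sigma_n/\log n\to\infty$. If $\cL_n$ converges on $\Rd$ to the directed landscape, then $\cL_n$ converges on $\fX^\circ$ to the extended directed landscape.
\end{theorem}

In this generality we obtain only the upper bound at coinciding endpoints; see Proposition \ref{P:coupling}.

\subsection{A characterization of the extended landscape}

Both theorems come from a statement about the limit. Write
\[
\cL^k_{s,t}(\bx,\by)=\cL(\bx,s;\by,t),\qquad\Sigma^k_{s,t}(\bx,\by)=\sum_{a=1}^k\cL(x_a,s;y_a,t),\qquad \bx,\by\in\R^k_\le,
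\]
and denote metric composition by $(G\diamond H)(\bx,\by)=\sup_{\bz\in\R^k_\le}[G(\bx,\bz)+H(\bz,\by)]$. We use the same symbol when $G$ or $H$ is a function of $\bz$ alone. For $\bx\in\R^k_\le$ and $\bx'\in\R^{k-1}_\le$, sort the $2k-1$ coordinates, and let $\odd(\bx,\bx')\in\R^k_\le$ and $\even(\bx,\bx')\in\R^{k-1}_\le$ list those in odd and in even positions.

\begin{definition}\label{D:cand}
A \textbf{candidate extension} of $\cL$ is a family of random upper semicontinuous functions $\cM^k_{s,t}:\R^k_\le\times\R^k_\le\to\R$, indexed by $k\in\N$ and rational $s<t$, with the following properties. The first three hold almost surely for all arguments.
\begin{enumerate}[label=\Roman*.]
\item (Bounds) $\cM^1_{s,t}=\cL^1_{s,t}$ and $\cM^k_{s,t}\ge\cL^k_{s,t}$. Also,
$\cM^{k+l}_{s,t}((\bx,\bx'),(\by,\by'))\le\cM^k_{s,t}(\bx,\by)+\cM^l_{s,t}(\bx',\by')$.
\item (Composition) $\cM^k_{r,t}\le\cM^k_{r,s}\diamond\cM^k_{s,t}$ for $r<s<t$.
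\item (Sorting) For $k\ge2$,
\[
\cM^k_{s,t}(\bx,\by)+\cM^{k-1}_{s,t}(\bx',\by')\le\cM^k_{s,t}(\odd(\bx,\bx'),\odd(\by,\by'))+\cM^{k-1}_{s,t}(\even(\bx,\bx'),\even(\by,\by')).
\]
\item (Independence) Let $\cF_{s,t}$ be generated by the null sets and all $\cM^k_{s',t'}$ with $[s',t']\subset[s,t]$. These $\sigma$-algebras are independent over intervals with disjoint interiors.
\item (BK inequality) For all $s<t$ and every continuous $\psi:\R^2\to\R$,
\[
\sup_{\bx,\by}\big[\cM^2_{s,t}(\bx,\by)+\psi(x_1,y_1)+\psi(x_2,y_2)\big]
\]
is stochastically dominated by the sum of two independent copies of $\sup(\cL^1_{s,t}+\psi)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:char}
Every candidate extension satisfies $\cM^k_{s,t}=\cL^k_{s,t}$ almost surely, for all $k,s,t$.
\end{theorem}

We do not assume that $\cM$ is continuous, stationary, scale invariant, or a function of $\cL$. Property V cannot be dropped, since $\Sigma^k$ satisfies I--IV.

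\subsection{Consequences}

By \cite[Corollary 1.9]{DZ}, the parabolic Airy line ensemble $\cA$ is given by $\sum_{a\le k}\cA_a(y)=\cL(0^k,0;y^k,1)$, where $y^k=(y,\dots,y)$. This gives the first part of the next corollary.

\begin{corollary}\label{C:opt}
Suppose that the conditions (a)--(c) of Theorem \ref{T:main} hold.
\begin{enumerate}[label=(\roman*)]
\item The curves $y\mapsto\cL_n(0^k,0;y^k,1)-\cL_n(0^{k-1},0;y^{k-1},1)$, $k\in\N$, converge jointly to $\cA$. Here the second term is $0$ for $k=1$.
\item Take a coupling in which (c) holds almost surely. Fix $\bu\in\fX$, let $\pi$ be its almost surely unique disjoint optimizer, and let $\bu_n\to\bu$. If $\beta=\infty$, then almost surely every sequence of lattice optimizers for $\bu_n$ converges uniformly to $\pi$ after rescaling. If $\beta<\infty$, then almost surely the Gibbs measure defined by \eqref{E:F} gives mass $1-o(1)$ to every uniform neighbourhood of $\pi$.
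\end{enumerate}
\end{corollary}

For $\beta=\infty$ and nonnegative weights, Greene's theorem identifies the curves in (i) with the rescaled rows of the RSK shape, up to finitely many corner weights. So convergence of the first row, as a space-time process, implies convergence of all the rows.

Condition (b) is known for exponential and geometric LPP \cite{DV21}, and for the log-gamma polymer with $\rho=1/2$ \cite{Zh}. Measuring time along a coordinate axis rather than along the diagonal moves rescaled times by $O(n^{-1/3})$ on compact sets, and so does not affect (b).

\begin{corollary}
Exponential LPP, geometric LPP, and the log-gamma polymer in the diagonal direction converge to the extended directed landscape on $\fX$, and Corollary \ref{C:opt} holds for them.
\end{corollary}

\subsection{Related work}

Two questions left open in \cite{DZ} have since been answered. Dauvergne and Vir\'ag \cite{DV24} inverted the limiting RSK map, and Dauvergne and Pankratz \cite{DP} showed that every weak optimizer of the extended landscape is disjoint. These results concern $\cL$ itself and do not say which models converge to it. Convergence to the Airy line ensemble, as in Corollary \ref{C:opt}(i), was known for solvable LPP models \cite{DNV} and for the log-gamma polymer \cite{AH}. The characterization in \cite{AH} also recovers lower lines from the top one, but it needs a Gibbs property, which is not available for general weights.

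The work closest in spirit is the characterization of the directed landscape by Dauvergne and Zhang \cite{DZ24}, from which we take the idea of a Lindeberg exchange of thin time slabs. Our induction on $k$ adapts the interlacing argument of \cite[Section 8.3]{DZ}. Interlacing and the van den Berg--Kesten inequality \cite{BK} were applied to disjoint optimizers by Basu, Ganguly, Hammond and Hegde \cite{BGHH}. At positive temperature, Ganguly, Hegde and Zhang \cite{GHZ} proved inequalities of BK type for solvable polymers. The version that we need is coarse, and it holds for all independent weights. Our sorting inequality for polymers is a case of Skandera's inequalities for totally nonnegative matrices \cite{Sk}. The use of parallel corridors to improve lower tails follows the bootstrapping idea of Ganguly and Hegde \cite{GH}.

\subsection{Outline of the paper and ideas of the proofs}

Section \ref{S:prelim} collects facts about $\cL$ and Brownian motion. Section \ref{S:char} proves Theorem \ref{T:char}, whose main case is $k=2$. We replace $\cM^2$ by $\cL^2$ in $1/r$ slabs of length $r$, one after another. Each exchange costs at most about $r^{1/3}$, and it costs nothing unless the two optimal paths nearly touch. So we must show that there are far fewer than $r^{-1/3}$ near touches. The obstacle is that the future of each slab is governed by $\cM$, about which we know very little.

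We get around this by first removing the disjointness constraint from the past. In that problem, property V shows that each near touch makes a certain monotone quantity grow by about $r^{1/3}$ with positive probability. The total growth has finite mean, so there are at most about $r^{-1/3}$ near touches. This is exactly the critical number. When we restore the constraint in the past, a near touch also requires a second, independent Brownian motion to stay below a barrier. That gains a power of $r$, which is enough.

Section \ref{S:lattice} shows that subsequential limits of lattice models are candidate extensions, and proves Theorem \ref{T:array}. Section \ref{S:coincide} shows that paths with adjacent endpoints can be pulled apart cheaply, and proves Theorem \ref{T:main} and Corollary \ref{C:opt}.

\section{The extended landscape and Brownian motion}\label{S:prelim}

All Brownian motions are two-sided with variance $2$. A point $\bz$ is \textbf{$\kappa$-maximal} for a function $G$ if $G(\bz)\ge\sup G-\kappa$. For continuous $a,\phi_1,\phi_2:\R\to\R$ and $\bz\in\R^2_\le$, we write
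\[
(a\oplus a)(\bz)=a(z_1)+a(z_2),\qquad f_\phi(\bz)=\phi_1(z_1)+\phi_1(z_2)+\max_{[z_1,z_2]}(\phi_2-\phi_1).
\]

\subsection{Known properties}

\begin{prop}\label{P:inputs}
The extended landscape has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is continuous, has independent increments in time, and is invariant in law under translations, KPZ rescaling and the time-reversing flip. Almost surely $\cL^k_{r,t}=\cL^k_{r,s}\diamond\cL^k_{s,t}$ for all $r<s<t$.
\item (Shape bound) For $k\in\N$, $\eta\in(0,1/3)$ and a bounded interval $I$, there is a random $R$ with finite moments such that for all $s<t$ in $I$ and all $\bx,\by$,
\[
\Big|\cL^k_{s,t}(\bx,\by)+\frac{|\bx-\by|^2}{t-s}\Big|\le R\,(1+|\bx|+|\by|)^\eta\,(t-s)^{1/3-\eta}.
\]
\item Almost surely, optimizers exist for all endpoints. For fixed $(\bx,s;\by,t)$, almost surely the optimizer $\pi$ is unique, and for every $r\in(s,t)$ the only maximizer of $\cL^k_{s,r}(\bx,\cdot)+\cL^k_{r,t}(\cdot,\by)$ is $\pi(r)$.
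\item $\cL^1_{0,1}(0,\cdot)=\cA_1$ and $\cL^2_{0,1}((0,0),\cdot)=f_{(\cA_1,\cA_2)}$, where $\cA_1>\cA_2$.
\item On $[-d,d]$, the increments of $(\cA_1,\cA_2)$ are absolutely continuous with respect to those of two independent Brownian motions. An event of Brownian probability $q$ has probability at most $C_d\,q^{1/2}$.
\item The field $\cR(x,y)=\cL^1_{0,1}(x,y)+(x-y)^2$ is stationary on $\R^2$. As $u\to\infty$, we have $\p(\cR(0,0)>u)=\exp(-(4/3+o(1))u^{3/2})$. The H\"older-$1/3$ seminorm of $\cR$ on $[0,1]^2$ exceeds $u$ with probability at most $C\exp(-cu^{3/2})$.
\end{enumerate}
\end{prop}

In \cite{DZ}, part (i) is Theorems 1.4 and 1.6, Proposition 6.9 and Lemma 6.10; part (ii) follows from Lemma 6.7; and part (iv) is Proposition 5.9. Part (iii) is Theorem 1.7 with Lemmas 7.2 and 7.4, since a second maximizer would give a second optimizer by concatenation. Part (v) follows from Theorem 8.10 there, which builds on \cite{CH,CHH}. Part (vi) is the Tracy--Widom tail together with Lemmas 3.3, 5.5 and 5.6.

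\subsection{Sorting and stationarity}

\begin{lemma}\label{L:sortL}
The functions $\cL^k_{s,t}$ satisfy the sorting inequality III.
\end{lemma}

\begin{proof}
Take optimizers for the two terms on the left, and sort their $2k-1$ paths at each time. No three paths meet at an interior time, so the odd paths are disjoint, and so are the even ones. Crossing of geodesics gives $\cL^1_{r,r'}(x,y')+\cL^1_{r,r'}(x',y)\le\cL^1_{r,r'}(x,y)+\cL^1_{r,r'}(x',y')$ for $x\le x'$ and $y\le y'$. Hence sorting does not decrease the sum over any partition of $[s,t]$. The total length is the infimum of these sums over partitions, so it does not decrease either.
\end{proof}

The next lemma is known; see \cite{MQR} for one path and \cite{DV24} for several. We give a short derivation of the form that we use.

\begin{lemma}\label{L:stat}
Let $B=(B_1,B_2)$ be independent Brownian motions, independent of $\cL$, and let $s>0$. Modulo additive constants, $B_1\diamond\cL^1_{0,s}$ has the law of $B_1$, and $f_B\diamond\cL^2_{0,s}$ has the law of $f_B$.
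\end{lemma}

\begin{proof}
For $T\ge1$, let $\cA^T_i(w)=T^{1/3}(\cA_i(T^{-2/3}w)-\cA_i(0))$, taken independent of $\cL_{0,s}$. Modulo constants, $f_{\cA^T}$ has the law of $\cL^2_{-T,0}((0,0),\cdot)$, so $f_{\cA^T}\diamond\cL^2_{0,s}$ has the law of $f_{\cA^{T+s}}$. By Proposition \ref{P:inputs}(v), backward martingale convergence and Blumenthal's law, $\cA^T\to B$ in law as $T\to\infty$.

By the shape bound, we can pass to the limit in the composition provided that $f_{\cA^T}(\bz)\le C_T(1+|\bz|)$ with $C_T$ tight. For $|\bz|\le T^{2/3}$ this holds for Brownian motions, and it transfers by absolute continuity on $[-1,1]$. For $|\bz|>T^{2/3}$, use $f_{\cA^T}\le T^{1/3}(2\sup\cA_1-\cA_1(0)-\cA_2(0))$. The proof for one path is the same.
\end{proof}

\subsection{Regular scales}

Put $\Lambda(x,z)=(1+|x-z|)(1+|x|+|z|)^{1/10}$, and note that $\Lambda(x,0)\le3$ for $|x|\le1$. We call a scale $j\in\N$ \textbf{$K$-regular} for a function $b$ at $v$ if
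\[
|b(x)-b(z)|\le K2^{-j}\Lambda\big(4^j(x-v),4^j(z-v)\big)\qquad\text{for all }x,z\in\R.
\]

\begin{lemma}\label{L:regular}
For every $A>0$ there is $K$ with the following property. For a Brownian motion $B$, a point $v$ and a finite set $\cJ\subset\N$, with probability at least $1-e^{-A|\cJ|}$ at least three quarters of the scales in $\cJ$ are $K$-regular for $B$ at $v$.
\end{lemma}

\begin{proof}
Take $v=0$ and let $\Delta(w)=(w\wedge(1-w))^+$. Expanding white noise in the Haar basis gives
\[
B(x)-B(z)=\sum_{i,l\in\Z}\xi_{i,l}\,2^{-i/2}\big[\Delta(2^ix-l)-\Delta(2^iz-l)\big]
\]
with i.i.d.\ Gaussians $\xi_{i,l}$. The variables $\xi_i=\sup_l|\xi_{i,l}|/(1+|l|)^{1/10}$ are i.i.d.\ and have all exponential moments. Consider the contribution of level $i=2j+q$ to the function $w\mapsto2^jB(4^{-j}w)$. For $q\ge0$, its size at $w$ is at most $2^{-q/2}\xi_i(2+2^q|w|)^{1/10}$. For $q<0$, its slope at $w$ is at most $2^{q/2}\xi_i(2+|w|)^{1/10}$. Hence $j$ is $K_j$-regular for $K_j=C\sum_q2^{-2|q|/5}\xi_{2j+q}$.

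Now $\sum_{j\in\cJ}K_j=\sum_ic_i\xi_i$, where $0\le c_i\le C'$ and $\sum_ic_i\le C'|\cJ|$ for an absolute constant $C'$. By Jensen's inequality, $\E\exp(\sum_{j\in\cJ}K_j)\le(\E e^{C'\xi_0})^{|\cJ|}$. If a quarter of the $K_j$ exceed $K$, then their sum exceeds $K|\cJ|/4$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{L:barrier}
For every $u$ there is $c>0$ such that for all $J\in\N$ and $S\subset\{1,\dots,J\}$ with $|S|\ge3J/4$,
\[
\p\big(2^jB(4^{-j})\le u\text{ for all }j\in S\big)\le2e^{-cJ}.
\]
\end{lemma}

\begin{proof}
Let $X_j=2^jB(4^{-j})$. Then $X_j=X_{j+1}/2+\zeta_j$, where $\zeta_j$ is a Gaussian of variance $3/2$ independent of $(X_i)_{i>j}$. Take $K$ from Lemma \ref{L:regular} with $A=1$, and call $j\in S$ a trial if $X_{j+1}\ge-3K$. With probability at least $1-e^{-J}$ there are at least $J/2$ trials. Reveal the $X_j$ in decreasing order of $j$. At each trial, the conditional probability that $X_j>u$ is at least a positive constant.
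\end{proof}

\section{Candidate extensions}\label{S:char}

In this section we prove Theorem \ref{T:char} by induction on $k$. Fix $k\ge2$ and assume that $\cM^l=\cL^l$ for $l<k$. Rational time shifts and rescalings preserve Definition \ref{D:cand}, so it is enough to show that $\cM^k_{0,1}\le\cL^k_{0,1}$. Property I gives $\cL^k\le\cM^k\le\Sigma^k$.

\subsection{Exchanging slabs}

Fix a rational $T>1$ and a point $\by\in\R^k_\le$, and let $\by'=(y_1,\dots,y_{k-1})$. For rational $s\in[-1,1]$, define
\[
g_1=\cL^k_{1,T}(\cdot,\by),\qquad g_s=\cM^k_{s,1}\diamond g_1\quad(s<1),\qquad h_s=\cL^{k-1}_{s,T}(\cdot,\by').
\]
The functions $g_s$ and $h_s$ are $\cF_{s,T}$-measurable. By I and II,
\begin{equation}\label{E:g}
\cL^k_{s,T}(\cdot,\by)\le g_s\le\Sigma^k_{s,T}(\cdot,\by),\qquad g_s\le\cM^k_{s,t}\diamond g_t\quad\text{for }s<t\le1.
\end{equation}
We also have
\begin{equation}\label{E:gsort}
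g_s(\bz)+h_s(\bw)\le g_s(\odd(\bz,\bw))+h_s(\even(\bz,\bw)).
\end{equation}
For $s=1$ this is Lemma \ref{L:sortL}, because $\odd(\by,\by')=\by$ and $\even(\by,\by')=\by'$. For $s<1$, combine that case with III, using $h_s=\cM^{k-1}_{s,1}\diamond h_1$.

Let $f_0$ be a random continuous function on $\R^k_\le$ with $f_0(\bx)\le C(1+|\bx|)$ for a random $C$. For $s\in[0,1]$ rational, set
\[
f_s=f_0\diamond\cL^k_{0,s}\quad(s>0),\qquad\Psi(s)=\sup(f_s+g_s).
\]
Thus $\Psi(s)$ uses $\cL^k$ on $[0,s]$ and $\cM^k$ on $[s,1]$. By \eqref{E:g}, $\Psi(s)\ge\Psi(1)=\sup(f_0+\cL^k_{0,T}(\cdot,\by))$. Our aim is to show that $\Psi(0)\le\Psi(1)$ for enough choices of $f_0$.

Fix $\eta\in(0,1/20)$, to be chosen later. For large $m\in\N$, put
\[
r=8^{-m},\qquad\T=\{r,2r,\dots,1\},\qquad\delta=r^{1/3-\eta/2}.
\]

\begin{lemma}\label{L:slab}
Almost surely there is $D<\infty$ such that the following holds for all large $m$. If $s\in\T$ and $\Psi(s-r)>\Psi(s)$, then $\Psi(s-r)\le\Psi(s)+2\delta$, and there are $\bx,\bz\in\R^k_\le\cap[-D,D]^k$ such that
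\begin{enumerate}[label=(\roman*),nosep]
\item $\cM^k_{s-r,s}(\bx,\bz)>\cL^k_{s-r,s}(\bx,\bz)$;
\item $\bz$ is $2\delta$-maximal for $f_s+g_s$;
\item $|\bx-\bz|^2\le r\,(f_{s-r}(\bx)-f_{s-r}(\bz)+2\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(\bx,\bz)=f_{s-r}(\bx)+\cM^k_{s-r,s}(\bx,\bz)+g_s(\bz)$, so that $\Psi(s-r)\le\sup H$ by \eqref{E:g}. By the shape bound, there is a random $C$ not depending on $s$ or $m$ such that
\[
H(\bx,\bz)\le C(1+|\bx|)+\Sigma^k_{s-r,T}(\bx,\by),\qquad H(\bx,\bz)\le C(1+|\bz|)+\Sigma^k_{s,T}(\bz,\by).
\]
So there is a random $D$ such that $H(\bx,\bz)\ge\Psi(1)$ implies $\bx,\bz\in[-D,D]^k$. For large $m$ and arguments in this box, the shape bound gives
\begin{equation}\label{E:thin}
\big|\cL^1_{s-r,s}(x,z)+(x-z)^2/r\big|\le\delta/k,\qquad\big|\cL^k_{s-r,s}(\bx,\bz)+|\bx-\bz|^2/r\big|\le\delta.
\end{equation}
In particular $\cM^k_{s-r,s}\le\cL^k_{s-r,s}+2\delta$ there.

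Take any $(\bx,\bz)$ with $H(\bx,\bz)>\Psi(s)$. Then $H(\bx,\bz)\le f_s(\bz)+g_s(\bz)+2\delta$. This proves (ii) and the bound on $\Psi(s-r)$. Also $H(\bx,\bz)>f_s(\bz)+g_s(\bz)$, so
\[
f_{s-r}(\bx)+\cM^k_{s-r,s}(\bx,\bz)>f_{s-r}(\bw)+\cL^k_{s-r,s}(\bw,\bz)\qquad\text{for every }\bw.
\]
The choice $\bw=\bx$ gives (i), and the choice $\bw=\bz$ gives (iii).
\end{proof}

\subsection{Near touches with an unconstrained past}

In this subsection and the next two, $k=2$. Fix $d\in\N$ and set
\[
\ep=r^{2/3-\eta}=\delta^2,\qquad\kappa=r^{1/3-\eta},\qquad V=\ep\Z\cap[-d,d].
\]
For $v\in V$, write $v'=v+2\ep$ and $\bv=(v,v')$. Constants $C$ may depend on $d,\eta,T,\by$, but not on $m$. For $v\in\R$, $j\in\N$ and $K>0$, define
\[
\varphi_{v,j}(x)=-2^{-j}(1+4^j|x-v|)^{1/3},\qquad\psi_{v,j}(x,z)=K2^{-j}\Lambda\big(4^j(x-v),4^j(z-v)\big)+\varphi_{v,j}(x).
\]

The next lemma is our only use of property V. It says that, with positive probability, a slab contains a route so favourable that two paths sharing it beat every pair allowed by $\cM$.

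\begin{lemma}\label{L:highway}
For every $K$ there are $p,e_0>0$ with the following property. Let $s\in\Q$, $j\in\N$, $t=s-8^{-j}$, and $|w-v|\le e_04^{-j}$. Put
\[
S=\sup_{\bx,\bz}\big[\cM^2_{t,s}(\bx,\bz)+\psi_{v,j}(x_1,z_1)+\psi_{v,j}(x_2,z_2)\big].
\]
Then with probability at least $p$,
\begin{equation}\label{E:highway}
\cL^1_{t,s}(v,v)+\cL^1_{t,s}(v,w)\ge S+(3K+8)2^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
By V and rescaling, $2^jS$ is dominated by the sum of two independent copies $Y,Y'$ of
\[
\sup_{x,z}\big[\cR(x,z)-(x-z)^2+K\Lambda(x,z)-(1+|x|)^{1/3}\big].
\]
Young's inequality gives $K\Lambda(x,z)\le(x-z)^2/2+C(1+|x|)^{2/9}$. So the deterministic part is at most $C-c(|x|+|z|)^{1/3}$.

Compare $\cR$ on $[0,1]^2$ with its values on a fixed, sufficiently fine grid. By Proposition \ref{P:inputs}(vi), the maximum on the grid exceeds $0.99u$ with probability at most $C\exp(-1.3u^{3/2})$, and the same bound holds for the probability that the error exceeds $0.01u$. Summing over unit squares gives $\p(Y>u)\le C\exp(-u^{3/2})$. If $Y+Y'>2u$, then $(Y^+)^{3/2}+(Y'^+)^{3/2}\ge2u^{3/2}$ by convexity. Markov's inequality therefore gives $\p(2^jS>2u)\le C\exp(-1.8u^{3/2})$.

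On the other hand, $U=2^j\cL^1_{t,s}(v,v)$ has the law of $\cR(0,0)$. Since $4/3<1.8$, there are $u$ and $p>0$, depending only on $K$, such that
\[
\p(2U-2^jS\ge3K+9)\ge\p(U\ge u+2K+5)-\p(2^jS>2u)\ge2p.
\]
By continuity, $\p(2^j\cL^1_{t,s}(v,w)<U-1)\le p$ if $e_0$ is small enough.
\end{proof}

\begin{prop}\label{P:free}
Let $B$ be a Brownian motion independent of $\cM$. For large $m$,
\[
\sum_{s\in\T}\sum_{v\in V}\p\big(\bv\text{ is $5\kappa$-maximal for }B\oplus B+g_s\big)\le Cr^{-1/3-11\eta}.
\]
\end{prop}

We first choose a scale at which $B$ is regular near $v$, and tilt $B$ so that $\bv$ beats all distant competitors. Lemma \ref{L:highway} then converts the event into an increment of a monotone process.

\begin{proof}
\textbf{Step 1: Tilting.}
Let $\cJ$ be the set of integers in $[(1-6\eta)m,(1-3\eta)m]$. For $j\in\cJ$ we have $\kappa\le2^{-j}\le r^{1/3-2\eta}$ and $\ep\le r^\eta4^{-j}$. By Lemma \ref{L:regular} there is $K=K(\eta)$ such that, for each $v$, some $j\in\cJ$ is $K$-regular for $B$ at $v$ with probability at least $1-r^2$.

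Let $E_{s,v,j}$ be the set of continuous functions $b$ such that $j$ is $K$-regular for $b$ at $v$, and $\bv$ is $5\kappa$-maximal for $b\oplus b+g_s$. This set is determined by $g_s$ and is invariant under adding constants. The integral $\int(\varphi_{v,j}')^2$ is finite and does not depend on $v$ or $j$. By the Cameron--Martin theorem and H\"older's inequality,
\[
\p(B\in E_{s,v,j})\le C\,\p(B-\varphi_{v,j}\in E_{s,v,j})^{1-\eta}\le Cr^{-3\eta}\,\p(B-\varphi_{v,j}\in E_{s,v,j})+Cr^2.
\]
There are $O(r^{-5/3})$ pairs $(s,v)$, and $|\cJ|\le m\le Cr^{-\eta}$. So it suffices to prove that, for each $j\in\cJ$,
\begin{equation}\label{E:goal}
\sum_{s\in\T}\sum_{v\in V}\p(B-\varphi_{v,j}\in E_{s,v,j})\le Cr^{-1/3-7\eta}.
\end{equation}

\textbf{Step 2: A monotone process.}
Let $a_{-1}=B$ and $a_t=B\diamond\cL^1_{-1,t}$ for $t>-1$. For rational $t\in[-1,1]$, let $\Phi(t)=\sup(a_t\oplus a_t+g_t)$. By \eqref{E:g} and the bound $\cM^2\le\Sigma^2$, for $t<s$ we have
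\begin{equation}\label{E:Phi}
\Phi(t)\le\sup_{\bx,\bz}\big[(a_t\oplus a_t)(\bx)+\cM^2_{t,s}(\bx,\bz)+g_s(\bz)\big]\le\Phi(s).
\end{equation}
Moreover $\Phi(1)\le a_T(y_1)+a_T(y_2)$ and $\Phi(-1)\ge\cL^2_{-1,T}((0,0),\by)$. So $\E[\Phi(1)-\Phi(-1)]<\infty$ by the shape bound.

Now fix $s\in\T$ and $j\in\cJ$, and let $t=s-8^{-j}$. Call $v\in V$ \textbf{marked} if $a_t-\varphi_{v,j}\in E_{s,v,j}$. By Lemma \ref{L:stat} and IV, the inner sum in \eqref{E:goal} is the expected number of marked points.

\textbf{Step 3: Marked points lie close together.}
Let $G=a_t\oplus a_t+g_s$. If $v$ is marked, then for every $w\in V$, with $\bw=(w,w+2\ep)$,
\[
G(\bw)+2^{-j}(4^j|v-w|)^{1/3}\le G(\bv)+3\cdot2^{-j}+5\kappa\le G(\bv)+8\cdot2^{-j}.
\]
If $w$ is also marked, then adding the symmetric inequality gives $|v-w|\le512\cdot4^{-j}$. So there are at most $C4^{-j}/\ep$ marked points.

\textbf{Step 4: A marked point makes $\Phi$ grow.}
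Suppose that $v$ is marked, and let $b=a_t-\varphi_{v,j}$. Then $b(v')\le b(v)+3K2^{-j}$, so
\[
g_s(\bz)\le2b(v)+g_s(\bv)+(3K+5)2^{-j}-b(z_1)-b(z_2)\qquad\text{for all }\bz.
\]
Regularity also gives $a_t(x)-b(z)\le\psi_{v,j}(x,z)$. By \eqref{E:Phi}, with $S$ as in Lemma \ref{L:highway},
\[
\Phi(t)\le2b(v)+g_s(\bv)+(3K+5)2^{-j}+S.
\]
In the other direction,
\[
\Phi(s)\ge a_s(v)+a_s(v')+g_s(\bv)\ge2b(v)-2\cdot2^{-j}+\cL^1_{t,s}(v,v)+\cL^1_{t,s}(v,v')+g_s(\bv).
\]
So $\Phi(s)-\Phi(t)\ge2^{-j}$ on the event \eqref{E:highway} with $w=v'$. That event lies in $\cF_{t,s}$, and the set of marked points is independent of $\cF_{t,s}$. Applying this to the leftmost marked point gives
\[
p\,2^{-j}\,\p(\text{some point is marked})\le\E[\Phi(s)-\Phi(s-8^{-j})].
\]
Since $\Phi$ is monotone, the right-hand side sums over $s\in\T$ to at most $C8^{-j}/r$. With Step 3, this bounds the left-hand side of \eqref{E:goal} by $C16^{-j}/(\ep r)\le Cr^{-1/3-7\eta}$.
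\end{proof}

\subsection{Near touches with a constrained past}

Define the gap $\Gamma_s=h_s\oplus h_s-g_s$. Taking $\bw$ outside $[z_1,z_2]$ in \eqref{E:gsort} shows that
\begin{equation}\label{E:gap}
\Gamma_s(\tilde\bz)\le\Gamma_s(\bz)\qquad\text{whenever }[z_1,z_2]\subset[\tilde z_1,\tilde z_2].
\end{equation}

\begin{prop}\label{P:constrained}
There is an absolute constant $c_0\in(0,1/3)$ with the following property. Let $B=(B_1,B_2)$ be independent Brownian motions, independent of $\cM$. For large $m$,
\[
\sum_{s\in\T}\sum_{v\in V}\p\big(\bv\text{ is $\kappa$-maximal for }f_B+g_s\big)\le Cr^{c_0-1/3-11\eta}.
\]
\end{prop}

\begin{proof}
Fix $s$ and $v$, and let $J=\lfloor m/2\rfloor$. Let $K_0$ be given by Lemma \ref{L:regular} with $A=8\log8$, and put
\[
S=\big\{j\le J:\ |h_s(v+4^{-j})-h_s(v)|\le3K_02^{-j}\big\}.
\]
Consider the event that $|S|\ge3J/4$ and that each of $B_1,B_2,h_s$ oscillates by at most $\kappa/3$ on $[v,v']$. The function $h_s$ is a shifted copy of $\cA_1$, rescaled to time $T-s\in[T-1,T]$. Also $\kappa/\sqrt\ep=r^{-\eta/2}$. So by Proposition \ref{P:inputs}(v), this event fails with probability at most $Cr^2$. Suppose that it holds, and that $\bv$ is $\kappa$-maximal for $G=f_B+g_s$. We derive two consequences.

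The first is that $\bv$ is $5\kappa$-maximal for $G_0=B_1\oplus B_1+g_s$. Write $G_0=W\oplus W-\Gamma_s$ with $W=B_1+h_s$. The difference $G(\bz)-G_0(\bz)=\max_{[z_1,z_2]}(B_2-B_1)$ increases with the interval $[z_1,z_2]$. Hence
\begin{equation}\label{E:G0}
G_0(\bz)\le G_0(\bv)+\kappa\qquad\text{whenever }[v,v']\subset[z_1,z_2].
\end{equation}
Together with \eqref{E:gap}, this gives $W\le W(v)+\kappa$ on $(-\infty,v]$ and $W\le W(v')+\kappa$ on $[v',\infty)$. Therefore $\sup W\le\min(W(v),W(v'))+2\kappa$. For arbitrary $\bz$, let $\tilde\bz=(z_1\wedge v,z_2\vee v')$. Any coordinate that has moved is now $v$ or $v'$, so \eqref{E:gap} and \eqref{E:G0} give $G_0(\bz)\le G_0(\tilde\bz)+4\kappa\le G_0(\bv)+5\kappa$.

For the second consequence, let $w\ge v'$. We have $f_B(v,w)\ge B_1(v)+B_2(w)$ and $f_B(\bv)\le B_1(v)+B_2(v)+2\kappa/3$. By \eqref{E:gap}, $g_s(v,w)-g_s(\bv)\ge h_s(w)-h_s(v)-\kappa/3$. Since $G(v,w)\le G(\bv)+\kappa$, we get
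\[
B_2(w)-B_2(v)+h_s(w)-h_s(v)\le2\kappa.
\]
For $j\le J$ we have $4^{-j}\ge2\ep$ and $2^{-j}\ge2\kappa$. Thus
\begin{equation}\label{E:B2}
2^j\big(B_2(v+4^{-j})-B_2(v)\big)\le3K_0+1\qquad\text{for all }j\in S.
\end{equation}

The first consequence and the set $S$ are determined by $(B_1,\cM)$. Given $(B_1,\cM)$ with $|S|\ge3J/4$, Lemma \ref{L:barrier} bounds the probability of \eqref{E:B2} by $Cr^{c_0}$, where $c_0$ is absolute. So
\[
\p(\bv\text{ is $\kappa$-maximal for }G)\le Cr^{c_0}\,\p(\bv\text{ is $5\kappa$-maximal for }G_0)+Cr^2.
\]
Now sum over $s$ and $v$, and apply Proposition \ref{P:free}.
\end{proof}

\subsection{Two paths}

\begin{proof}[Proof of Theorem \ref{T:char} for $k=2$]
Take $\eta=c_0/20$ and $f_0=f_B$, where $B=(B_1,B_2)$ is as in Proposition \ref{P:constrained}.

\textbf{Step 1: $\Psi(0)\le\Psi(1)$.}
Let $N_m$ be the number of pairs $(s,v)\in\T\times V$ such that $\bv$ is $\kappa$-maximal for $f_s+g_s$. By IV and Lemma \ref{L:stat}, $f_s$ is independent of $g_s$ and has the law of $f_B$ modulo constants. So $\E[\kappa N_m]\le Cr^{c_0-12\eta}$ by Proposition \ref{P:constrained}, and $\kappa N_m\to0$ almost surely.

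Gaussian tails, Proposition \ref{P:inputs}(v) and the Borel--Cantelli lemma show that, almost surely, for all large $m$ and all $s\in\T\cup\{0\}$,
\begin{equation}\label{E:modulus}
|f_s(\bx)-f_s(\bz)|\le m(|\bx-\bz|+r)^{1/2},\qquad|h_s(x)-h_s(z)|\le m(|x-z|+r)^{1/2}
\end{equation}
whenever all coordinates lie in $[-d-1,d+1]$. Work on the event $D<d-1$, with $m$ large. Suppose that $\Psi(s-r)>\Psi(s)$, and take $\bx,\bz$ from Lemma \ref{L:slab}. Since $rm\ll\ep^{3/2}$ and $r\delta\ll\ep^2$, part (iii) of that lemma and \eqref{E:modulus} give $|\bx-\bz|<\ep/4$.

By part (i), $\Sigma^2_{s-r,s}(\bx,\bz)>\cL^2_{s-r,s}(\bx,\bz)$. So geodesics from $x_1$ to $z_1$ and from $x_2$ to $z_2$ across the slab must meet. Exchanging their ends gives
\[
\cL^1_{s-r,s}(x_1,z_2)+\cL^1_{s-r,s}(x_2,z_1)\ge\cL^1_{s-r,s}(x_1,z_1)+\cL^1_{s-r,s}(x_2,z_2).
\]
By \eqref{E:thin}, this implies $(x_2-x_1)(z_2-z_1)\le r\delta$. Hence $z_2-z_1\le\ep$, and $[z_1,z_2]\subset[v,v']$ for some $v\in V$. Write $f_s+g_s=f_s+h_s\oplus h_s-\Gamma_s$. By \eqref{E:gap} and \eqref{E:modulus}, moving from $\bz$ to $\bv$ lowers this function by at most $Cm\delta$. As $Cm\delta+2\delta\le\kappa$, the point $\bv$ is $\kappa$-maximal.

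Therefore $\Psi(0)-\Psi(1)\le2\delta N_m\le\kappa N_m\to0$. Since $d$ is arbitrary, $\Psi(0)\le\Psi(1)$ almost surely.

\textbf{Step 2: Removing the boundary data.}
By Fubini's theorem, for almost every $\cM$ the inequality
\begin{equation}\label{E:phi}
\sup(f_\phi+g_0)\le\sup\big(f_\phi+\cL^2_{0,T}(\cdot,\by)\big)
\end{equation}
holds for Wiener-almost every $\phi=(\phi_1,\phi_2)$. Both $g_0$ and $\cL^2_{0,T}(\cdot,\by)$ decay quadratically, so both sides are continuous in the norm $\sup_w|\phi(w)|/(1+|w|)$. In this norm, every ball around a bounded continuous $\phi$ with $\phi(0)=0$ has positive Wiener measure. Constants do not affect \eqref{E:phi}, so it holds for all bounded continuous $\phi$.

Given $\bx\in\R^2_\le$ with midpoint $\bar x$, take
\[
\phi_1(w)=-\min(1,|w-x_1|,|w-x_2|),\qquad\phi_2(w)=\phi_1(w)-\min(1,|w-\bar x|).
\]
Then $f_\phi\le0$, with equality only at $\bx$. Apply \eqref{E:phi} to $N\phi$ and let $N\to\infty$ to get $g_0(\bx)\le\cL^2_{0,T}(\bx,\by)$. So almost surely, for all $\bx,\bz$ and all rational $\by$ and $T>1$,
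\[
\cM^2_{0,1}(\bx,\bz)\le\cL^2_{0,T}(\bx,\by)-\cL^2_{1,T}(\bz,\by).
\]
Let $T\downarrow1$ with $|\by-\bz|\le T-1$. By continuity and the shape bound, the right-hand side tends to $\cL^2_{0,1}(\bx,\bz)$.
\end{proof}

\subsection{Three or more paths}

\begin{proof}[Proof of Theorem \ref{T:char} for $k\ge3$]
Fix $S<0$ and $\bx^0\in\R^k_\le$, and let $\bx'$ consist of the first $k-1$ coordinates of $\bx^0$. Take $f_0=\cL^k_{S,0}(\bx^0,\cdot)$. Put $G_s=f_s+g_s$ and $G'_s=\cL^{k-1}_{S,s}(\bx',\cdot)+\cL^{k-1}_{s,T}(\cdot,\by')$. By Lemma \ref{L:sortL} and \eqref{E:gsort},
\begin{equation}\label{E:GG}
G_s(\bz)+G'_s(\bw)\le G_s(\odd(\bz,\bw))+G'_s(\even(\bz,\bw)).
\end{equation}
Let $\gamma$ be the optimizer from $(\bx',S)$ to $(\by',T)$, and choose $b>0$ so that $\gamma_{i+1}-\gamma_i\ge10b$ on $[0,1]$ for all $i$. By Proposition \ref{P:inputs}(ii), (iii) and compactness, for large $m$ and all $s\in[0,1]$, every $2\delta$-maximal point of $G'_s$ is within $b$ of $\gamma(s)$.

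Suppose that $m$ is large and $\Psi(s-r)>\Psi(s)$, and take $\bx,\bz$ from Lemma \ref{L:slab}. By \eqref{E:GG}, the point $\even(\bz,\gamma(s))$ is $2\delta$-maximal for $G'_s$. So the entry in position $2i$ of the merged list is within $b$ of $\gamma_i(s)$. Thus at least $2i$ entries are at most $\gamma_i(s)+b$, and exactly $i$ of these come from $\gamma(s)$. It follows that $z_i\le\gamma_i(s)+b$. Symmetrically, $z_{i+1}\ge\gamma_i(s)-b$. Hence $z_{i+2}-z_i\ge8b$ for all $i$.

We can therefore split the indices into consecutive blocks $I$ of size at most two, whose $\bz$-coordinates are at least $4b$ apart. The functions $f_s$ are uniformly bounded on compact sets, so Lemma \ref{L:slab}(iii) gives $|\bx-\bz|\to0$ uniformly as $m\to\infty$. By the shape bound, optimizers from $(\bx_I,s-r)$ to $(\bz_I,s)$ stay within $b$ of $\bz_I$ for large $m$. Together they form a disjoint $k$-tuple. Property I and the inductive hypothesis now give
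\[
\cM^k_{s-r,s}(\bx,\bz)\le\sum_I\cL^{|I|}_{s-r,s}(\bx_I,\bz_I)\le\cL^k_{s-r,s}(\bx,\bz),
\]
which contradicts Lemma \ref{L:slab}(i). So $\Psi(0)\le\Psi(1)$. That is, almost surely, for all $\bx,\bz$ and all rational $\bx^0,\by,S,T$,
\[
\cM^k_{0,1}(\bx,\bz)\le\cL^k_{S,T}(\bx^0,\by)-\cL^k_{S,0}(\bx^0,\bx)-\cL^k_{1,T}(\bz,\by).
\]
To finish, let $S\uparrow0$ and $T\downarrow1$ with $|\bx^0-\bx|\le|S|$ and $|\by-\bz|\le T-1$.
\end{proof}

\section{Limits of lattice models}\label{S:lattice}

\subsection{Two inequalities at every temperature}

\begin{lemma}\label{L:sortF}
For fixed $j<j'$, the free energies $F(\cdot,j;\cdot,j')$ satisfy the sorting inequality III.
\end{lemma}

\begin{proof}
We use the colouring argument from the theory of totally nonnegative matrices \cite{Sk}. Colour a disjoint $k$-tuple red and a disjoint $(k-1)$-tuple blue, and extend every path by a dangling edge at each end. Let $U$ be the resulting multiset of edges with the colours forgotten. It determines the total weight. Sorting the $2k-1$ paths at each time and colouring them alternately gives another colouring of $U$ by disjoint tuples, whose endpoints are the odd and even lists. This proves the case $\beta=\infty$.

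For $\beta<\infty$, it suffices to show that for any prescribed colours of the dangling edges, the number of colourings of $U$ is either $0$ or a number that depends only on $U$. A doubled edge carries both colours. At a site visited once, the incoming and outgoing edges have the same colour. At a site visited twice, the two incoming edges have opposite colours, and so do the two outgoing edges. These are the only constraints, and they link the undoubled edges into cycles and into chains that end in dangling edges. The colours on a chain are fixed by its ends, and each cycle has exactly two colourings.
\end{proof}

For the BK inequality we use the Gumbel-max identity. It states that if the $G_i$ are independent standard Gumbel variables, then $\max_i(x_i+G_i)-\log\sum_ie^{x_i}$ is again standard Gumbel.

\begin{lemma}\label{L:BK}
Let $\mathcal P$ be a finite set of lattice paths, and let $H(\pi)=\omega(\pi)+c(\pi)$ for a deterministic function $c$. Set $Z=\sum_\pi e^{\beta H(\pi)}$, and let $Z_2$ be the sum of $e^{\beta(H(\pi)+H(\pi'))}$ over ordered pairs of disjoint paths. Let $Z'$ be an independent copy of $Z$. On an extension of the probability space there are standard Gumbel variables $\xi_1,\dots,\xi_4$ such that
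\[
\log Z_2+\xi_1+\xi_2\quad\text{is stochastically dominated by}\quad\log Z+\log Z'+\xi_3+\xi_4.
\]
For $\beta=\infty$ the same holds for the corresponding maxima, without the $\xi_i$.
\end{lemma}

\begin{proof}
Take $\beta=1$. Let $G_\pi,G'_\pi$, $\pi\in\mathcal P$, be independent standard Gumbel variables, and put
\[
X=\max_{\pi\cap\pi'=\emptyset}\big[H(\pi)+G_\pi+H(\pi')+G'_{\pi'}\big].
\]
Let $Z(\pi)$ be the sum of $e^{H(\pi')}$ over paths $\pi'$ disjoint from $\pi$. The maximum of $H(\pi)+\log Z(\pi)+G_\pi$ equals $\log Z_2+\xi_1$, and is attained at some $\pi_*$. The maximum of $H(\pi')+G'_{\pi'}$ over $\pi'$ disjoint from $\pi_*$ equals $\log Z(\pi_*)+\xi_2$. So $X\ge\log Z_2+\xi_1+\xi_2$.

Next go through the sites one at a time, and replace the weight $\omega$ seen by $\pi'$ with an independent copy $\omega'$. No pair uses a site twice. So each step changes the maximum from $\max(A,B+\omega,C+\omega)$ to $\max(A,B+\omega,C+\omega')$, where $(A,B,C)$ is independent of $(\omega,\omega')$. Given $(A,B,C)$, the new maximum stochastically dominates $\max(A,(B\vee C)+\omega)$, which is the old one. Once all sites have been treated, drop the disjointness constraint. This leaves $\log Z+\xi_3+\log Z'+\xi_4$. For $\beta=\infty$, use the same replacement with $G=G'=0$.
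\end{proof}

\subsection{Consequences of single-path convergence}

For the rest of this section we assume the hypotheses of Theorem \ref{T:array}. A path of duration $O(n)$ from a given site can reach only polynomially many sites, and $\log n=o(\beta\sigma_n)$. So whenever we decompose a partition function according to sites visited, the rescaled free energy is at most that of the largest term plus $o(1)$. We use this without further comment. Also $\ell_n\le n$ for large $n$, since $\cL_n(0,0;\pm1,1)$ must be finite.

\begin{lemma}\label{L:single}
In a coupling where $\cL_n\to\cL$ almost surely on $\Rd$, the following holds almost surely. Let $p_n\to p=(x,s)$ and $q_n\to q=(y,t)$ be rescaled sites, with $q_n$ no earlier than $p_n$.
\begin{enumerate}[label=(\roman*),nosep]
\item If $s=t$, then $\limsup\cL_n(p_n;q_n)\le0$, and it equals $-\infty$ when $x\ne y$.
\item If $s<t$ and $o_n$ are rescaled sites at intermediate times with $|o_n|\to\infty$, then $\cL_n(p_n;o_n)+\cL_n(o_n;q_n)\to-\infty$.
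\item Let $s<t$, let $\pi$ be a continuous path from $p$ to $q$, and let $b>0$. Restrict $\cL_n(p_n;q_n)$ to lattice paths that stay within $b$ of $\pi$. Its $\liminf$ is finite and at least $\|\pi\|_\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $p'=(x,s-e)$. Then $\cL_n(p_n;q_n)\le\cL_n(p';q_n)-\cL_n(p';p_n)$. Let $n\to\infty$ and then $e\downarrow0$, and use the shape bound. Accordingly, we set $\cL(x,s;y,s)=0$ if $x=y$, and $\cL(x,s;y,s)=-\infty$ otherwise.

It follows that for a compact $Q\subset\R^2$, the paths from $p_n$ to $q_n$ that visit $Q$ contribute at most
\begin{equation}\label{E:visit}
\sup_{o\in Q\cap(\R\times[s,t])}\big[\cL(p;o)+\cL(o;q)\big]
\end{equation}
in the limit. Rescaled steps have size at most $1/\ell_n$. So in (ii), for any fixed large $d$ and all large $n$, every path through $o_n$ visits the strip $d\le|z|\le d+1$. For this strip, \eqref{E:visit} tends to $-\infty$ as $d\to\infty$.

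For (iii), take a partition $(t_l)$ of $[s,t]$ on whose intervals $\pi$ oscillates by at most $b/10$. Consider lattice paths between sites converging to $(\pi(t_{l-1}),t_{l-1})$ and $(\pi(t_l),t_l)$. If the partition is fine enough, then by \eqref{E:visit} and the shape bound, those that reach distance $b/2$ from $\pi(t_{l-1})$ contribute strictly less than $\cL(\pi(t_{l-1}),t_{l-1};\pi(t_l),t_l)$ in the limit. The contribution of the remaining paths therefore converges to this value. Concatenating them proves (iii).
\end{proof}

\subsection{Identifying the limit}

The next proposition implies Theorem \ref{T:array}.

\begin{prop}\label{P:coupling}
Every subsequence has a further subsequence and a coupling in which the following holds almost surely. For every $\bu_n\to\bu$ in $\fX$ we have $\limsup\cL_n(\bu_n)\le\cL(\bu)$. If $\bu\in\fX^\circ$, then $\cL_n(\bu_n)\to\cL(\bu)$.
\end{prop}

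\begin{proof}
For $k\in\N$ and rational $s<t$, let $\cM^k_{n,s,t}$ equal $\cL_n(\cdot,s;\cdot,t)$ on strictly increasing tuples of rescaled sites in rows $\lfloor sn\rfloor$ and $\lfloor tn\rfloor$, and $-\infty$ elsewhere on $\R^k_\le\times\R^k_\le$. We use hypograph convergence of upper semicontinuous functions. Recall that $M_n\to M$ in this sense if $\limsup M_n(u_n)\le M(u)$ for all $u_n\to u$, and each $u$ has a \emph{recovery sequence} $u_n\to u$ with $M_n(u_n)\to M(u)$. For functions with values in $[-\infty,\infty]$ this topology is compact and metrizable \cite[Chapter 7]{RW}. By Skorokhod's theorem, we may pass to a subsequence and a coupling in which $\cL_n\to\cL$ on $\Rd$ and every $\cM^k_{n,s,t}$ has a limit $\cM^k_{s,t}$, almost surely.

If $\bu\in\fX^\circ$, the paths of an optimizer for $\bu$ are a positive distance apart. Applying Lemma \ref{L:single}(iii) to each of them, with $b$ small, gives
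\begin{equation}\label{E:lower}
\liminf\cL_n(\bu_n)\ge\cL(\bu).
\end{equation}

We now check that $\cM$ is a candidate extension. Clearly $\cM^1=\cL^1$. By \eqref{E:lower}, $\cM^k\ge\cL^k$ on a dense set, and so everywhere by upper semicontinuity. The remaining inequality in I holds on the lattice by definition, and III holds there by Lemma \ref{L:sortF}. Both pass to the limit along recovery sequences for the left-hand side.

For II, take a recovery sequence $(\bx_n,\by_n)$ for the left-hand side. There are $\bz_n$ with
\[
\cL_n(\bx_n,r;\by_n,t)\le\cL_n(\bx_n,r;\bz_n,s)+\cL_n(\bz_n,s;\by_n,t)+o(1).
\]
The right-hand side is at most the corresponding sum of single-path values, plus $o(1)$. So $\bz_n$ is bounded by Lemma \ref{L:single}(ii), and II follows by passing to a limit point. Property IV holds because intervals with disjoint interiors use disjoint sets of weights.

For V, apply Lemma \ref{L:BK} to the paths between rows $\lfloor sn\rfloor$ and $\lfloor tn\rfloor$ whose rescaled endpoints $x,y$ lie in $(-d,d)$. Take $c(\pi)$ to be $\sigma_n\psi(x,y)$ minus the centering in \eqref{E:Ln}, and divide by $\beta\sigma_n$ (by $\sigma_n$ if $\beta=\infty$). The Gumbel terms vanish in probability. The $\liminf$ of the two-path term is at least the supremum in V restricted to $(-d,d)^4$. There are $O(n^2)$ pairs of endpoints, so the $\limsup$ of the one-path term is at most $\sup(\cL^1_{s,t}+\psi)$. Letting $d\to\infty$ gives V.

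By Theorem \ref{T:char}, $\cM=\cL$. Now let $\bu_n\to\bu=(\bx,s;\by,t)$ be arbitrary, and take rational $s',t'$ with $s<s'<t'<t$. The argument for II gives
\[
\limsup\cL_n(\bu_n)\le(\Sigma^k_{s,s'}\diamond\cL^k_{s',t'}\diamond\Sigma^k_{t',t})(\bx,\by).
\]
Let $s'\downarrow s$ and $t'\uparrow t$. By the shape bound, the maximizing intermediate points tend to $\bx$ and $\by$, and the two outer terms have nonpositive $\limsup$. So $\limsup\cL_n(\bu_n)\le\cL(\bu)$. Together with \eqref{E:lower}, this proves the proposition.
\end{proof}

\section{Coinciding endpoints}\label{S:coincide}

We now work in the setting of Theorem \ref{T:main}. The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) are immediate.

\subsection{Weights and the single-path limit}

\begin{lemma}\label{L:ab}
Assume (a). Then $\E\omega^4<\infty$, and the maximum of $|\omega|$ over the rescaled sites in any compact set is $o(n^{1/3})$ in probability. Moreover, (b) holds.
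\end{lemma}

\begin{proof}
Up to a bounded error, $\omega(q)$ equals $\bar F(0;q)$ minus the larger of the values $\bar F(0;q')$ at the two predecessors $q'$ of $q$. The limit in (a) is continuous, so the maximum of $|\omega|$ over the rescaled sites in $[0,1]\times[1,2]$ is $o(n^{1/3})$ in probability. There are order $n^{5/3}$ such sites. Hence $\p(|\omega|>u)=o(u^{-5})$, which gives both claims about the weights.

For $o\in\Q^2$, translation invariance shows that $\cL_n(o;\cdot)$ converges to $\cL(o;\cdot)$. The reflection $(i,j)\mapsto(-i,-j)$ reverses paths and changes their weights only at the endpoints, so $\cL_n(\cdot;o)$ also converges to a continuous limit. Pass to a subsequence and a coupling in which all these functions converge almost surely.

The resulting function on $\Q^4\cap\Rd$ satisfies the reverse triangle inequality, has independent increments in time, and has the law of $\cL(o;\cdot)$ from each source $o$. By \cite[Theorem 1.1]{DZ24}, any such function extends continuously to a directed landscape $\cL$. By continuity, the limits above are $\cL(o;\cdot)$ and $\cL(\cdot;o)$. For $(p_n;q_n)\to(p;q)$, and rational points $o^-$ and $o^+$ slightly before and after $p$, we have
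\[
\cL_n(p_n;o^+)+\cL_n(o^+;q_n)\le\cL_n(p_n;q_n)\le\cL_n(o^-;q_n)-\cL_n(o^-;p_n).
\]
Let $n\to\infty$, and then let $o^\pm\to p$ at bounded slope. This gives $\cL_n(p_n;q_n)\to\cL(p;q)$.
\end{proof}

\subsection{Free energy in tubes}

From now on we assume (b). It remains to prove the lower bound at coinciding endpoints. Pulling adjacent paths apart involves every scale up to $n$, so we need summable tail bounds. We first show that these follow from tightness.

We use unscaled sites, and put $u(i,j)=i-\rho j$. A pair $(p;q)$ is \textbf{admissible of length $m$} if $q$ is $m\ge m_0$ rows after $p$ and $|u(q)-u(p)|\le m^{2/3}$. Here $m_0$ is chosen so that $m_0^{-1/3}<\rho\wedge(1-\rho)$. The \textbf{tube} of $(p;q)$ is the set of sites within horizontal distance $m^{2/3}$ of the segment from $p$ to $q$. It contains the lattice path obtained by rounding that segment down. Let $X(p;q)$ be the negative part of $\bar F(p;q)$, computed using only paths in the tube.

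\begin{lemma}\label{L:tubes}
There is $C$ such that for any $N$ admissible pairs of length at most $m$,
\[
\E\max X(p;q)\le C\big(N^{1/6}m^{1/3}+N^{1/4}m^{1/20}\big).
\]
\end{lemma}

\begin{proof}
The variables $X(p;q)/m^{1/3}$, over all $m$ and all admissible pairs of length $m$, form a tight family. Indeed, along any sequence of pairs with $m\to\infty$ we may translate $p$ to the origin, pass to a subsequence, and apply Lemma \ref{L:single}(iii) with $n=m$ to a straight line.

For $A\ge1$, define the norm $\|X\|_A=\inf\{\|Y\|_6+A\|Y'\|_4:X=Y+Y'\}$. It is monotone on nonnegative random variables. We may take $Y,Y'$ to be functions of $X$, so $\|X\mathbf 1_E\|_A\le\p(E)^{1/6}\|X\|_A$ for any event $E$ independent of $X$. Let $x(m)$ be the supremum of $\|X(p;q)\|_A$ over admissible pairs of length at most $m$. Using the rounded segment, we get $x(m)\le C_mA$. No constant in this proof depends on $A$.

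Put $\theta=5^{-20}$. Let $(p;q)$ be admissible of large length $m$, and set $l=\lfloor\theta m\rfloor$. Choose sites $p^\pm$ that are $l$ rows after $p$, and sites $q^\pm$ that are $l$ rows before $q$, at horizontal offsets $\pm l^{2/3}/2$ from the segment $[p,q]$, up to rounding. Cut each segment $[p^\pm,q^\pm]$ into $M=\lceil20/\theta\rceil$ nearly equal pieces with lattice endpoints. For large $m$, these pieces and the pairs $(p;p^\pm)$, $(q^\pm;q)$ are admissible, and their tubes lie inside the tube of $(p;q)$. The pieces have length at most $l/10$, so the tubes on the two sides are disjoint. The sums $Y^\pm$ of $X$ over the pieces on each side are therefore independent.

By tightness, choose $K$ so that $\p(Y^->Km^{1/3})\le M^{-6}$ in all cases. Taking the better of the two routes gives
\[
X(p;q)\le\sum_\pm\big[X(p;p^\pm)+X(q^\pm;q)\big]+Km^{1/3}+Y^+\mathbf 1(Y^->Km^{1/3}).
\]
Hence $\|X(p;q)\|_A\le5x(\theta m)+Km^{1/3}$. Since $5\theta^{1/20}=1$ and $5\theta^{1/3}<1$, induction gives $x(m)\le C(m^{1/3}+Am^{1/20})$.

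Now take $A=m^{1/3-1/20}$. Each $X(p;q)$ is then a sum $Y+Y'$ with $\|Y\|_6\le Cm^{1/3}$ and $\|Y'\|_4\le Cm^{1/20}$, and the lemma follows.
\end{proof}

\subsection{Separating the paths}

\begin{prop}\label{P:separate}
Fix $k$ and a compact set $Q\subset\R^2$. There is $C$ such that for every $r\in(0,1)$ and all large $n$, there is a random variable $Z_{n,r}$ with the following properties. First, $\limsup_n\p(Z_{n,r}>r^{1/36})\le Cr^{1/36}$. Second, for every strictly increasing $k$-tuple $(\bx,s)$ of rescaled sites in $Q$, there is a tuple $(\tilde\bx,\tilde s)$ of rescaled sites with
\[
0<\tilde s-s\le r,\qquad|\tilde\bx-\bx|\le Cr^{2/3},\qquad\tilde x_{a+1}-\tilde x_a\ge r^{2/3}/C,\qquad\cL_n(\bx,s;\tilde\bx,\tilde s)\ge-Z_{n,r}.
\]
The same holds backwards in time.
\end{prop}

The $a$th path will be displaced by about $at^{2/3}$ after $t$ steps. We route it through coarser and coarser grids, so that few tubes are needed in total.

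\begin{proof}
\textbf{Step 1: Disjoint chains.}
Fix a small $\delta=\delta(k)>0$. Let $t_l=(1+\delta)^ln^{1/4}$ for $0\le l\le l_*$, where $l_*$ is the last index with $t_l\le rn$. Let $\mathcal G_l$ be the grid of sites $(i,j)$ with $j\in\lfloor\delta^2t_l\rfloor\Z$ and $i-\lfloor\rho j\rfloor\in\lfloor\delta t_l^{2/3}\rfloor\Z$. Given a starting site $p$ and an index $a\le k$, consider the point at time $t_l$ after $p$ with $u=u(p)+at_l^{2/3}$. Round its time and then its $u$-coordinate down, to get $p_l\in\mathcal G_l$.

The pair $(p_l;p_{l+1})$ has length $\delta t_l(1+O(\delta))$ and $u$-displacement $O(k\delta t_l^{2/3})$. So it is admissible when $\delta$ is small. At time $t$ after $p$, its tube lies within $O(\delta^{2/3}+k\delta)t^{2/3}<t^{2/3}/3$ of $u(p)+at^{2/3}$. Hence, for an increasing tuple of starting sites, the chains of tubes with $a=1,\dots,k$ are disjoint. Their final sites lie in one row, and they form a tuple $(\tilde\bx,\tilde s)$ with the first three properties.

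Join each starting site $p$ to its $p_0$ by rounding the straight segment down. These $k$ segments are at least $1$ apart in every row, so the resulting paths are disjoint too.

\textbf{Step 2: The cost of the tubes.}
As $p$ and $a$ vary, at most $C(n/t_l)^{5/3}$ different pairs $(p_l;p_{l+1})$ occur. By Lemma \ref{L:tubes},
\[
\E\sum_{l<l_*}\max X(p_l;p_{l+1})\le C\sum_{l<l_*}\Big[(n/t_l)^{5/18}t_l^{1/3}+(n/t_l)^{5/12}t_l^{1/20}\Big]\le Cr^{1/18}n^{1/3}+Cn^{13/40}.
\]

\textbf{Step 3: The cost of the initial segments.}
There are $O(n^{5/3})$ initial segments, each with at most $n^{1/4}$ weights. Since $\E\omega^4<\infty$, a given segment has two weights with $|\omega|>n^{0.3}$ with probability $O(n^{-1.9})$. Let $Y$ be the sum of $|\omega|\mathbf 1(|\omega|\le n^{0.3})$ along a segment. Then $\E\exp(n^{-0.3}Y)\le2$ for large $n$, so $\p(Y>n^{0.31})\le2\exp(-n^{0.01})$.

With probability tending to one, the centered weight of every initial segment is therefore at least $-Cn^{0.31}-\max|\omega|$. This is $-o(n^{1/3})$ by Lemma \ref{L:ab}. Let $\sigma_nZ_{n,r}$ be the largest loss on an initial segment plus the sum in Step 2. Since $13/40<1/3$, Markov's inequality gives the tail bound. The backward construction is the same.
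\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:ab}, only (b)$\Rightarrow$(c) remains. Work along a subsequence and in a coupling given by Proposition \ref{P:coupling}, and let $\mathcal K\subset\fX$ be compact. That proposition gives $\sup_{\mathcal K}(\cL_n-\cL)^+\to0$ almost surely.

For small $r$, apply Proposition \ref{P:separate} at both ends of each $\bu\in\mathcal K$. This gives
\[
\cL_n(\bu)\ge\cL_n(\tilde\bu)-Z_{n,r}-Z'_{n,r}.
\]
Here $|\tilde\bu-\bu|\le Cr^{2/3}$, and $\tilde\bu$ lies in a compact subset of $\fX^\circ$ that depends only on $\mathcal K$ and $r$. On that subset $\cL_n\to\cL$ uniformly. Let $n\to\infty$ and then $r\to0$, and use the continuity of $\cL$. We obtain $\sup_{\mathcal K}(\cL-\cL_n)^+\to0$ in probability. Every subsequence has a further subsequence of this kind, so (c) holds.
\end{proof}

\subsection{Convergence of optimizers}

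\begin{proof}[Proof of Corollary \ref{C:opt}]
Part (i) is a marginal of (c). For (ii), write $\bu=(\bx,s;\by,t)$ and $\bu_n=(\bx_n,s_n;\by_n,t_n)$, extend $\pi$ by constants outside $[s,t]$, and fix $b>0$. Consider the lattice tuples whose rescaled position is at distance at least $b$ from $\pi$ at some time. Their rescaled free energy is at most
\[
\cL_n(\bx_n,s_n;\bz_n,r_n)+\cL_n(\bz_n,r_n;\by_n,t_n)+o(1)
\]
for some $(\bz_n,r_n)$ with $|\bz_n-\pi(r_n)|\ge b$.

Along a subsequence where $|\bz_n|\to\infty$, or where $r_n$ tends to $s$ or $t$, this tends to $-\infty$. To see this, bound it by single-path values and use Lemma \ref{L:single}(i), (ii). Along a subsequence where $(\bz_n,r_n)\to(\bz,r)$ with $s<r<t$, its limit is strictly less than $\cL(\bu)$, by Proposition \ref{P:inputs}(iii).

So the free energy of these tuples falls short of the total by at least $c\sigma_n$ for all large $n$, where $c>0$ is random. If $\beta=\infty$, none of them is an optimizer. If $\beta<\infty$, their Gibbs probability is at most $e^{-c\beta\sigma_n}$.
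\end{proof}

\end{document}
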